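\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\mult}{\operatorname{mult}_\pi}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Sharp decay exponents]{Sharp decay exponents for multilinear oscillatory integrals in higher dimensions and an algorithm of localization in phase space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact decay exponent of the trilinear oscillatory integral of convolution type on $\R^d\times\R^d$, for every $d$ and every smooth phase of finite type, on a tetrahedron of Lebesgue exponents. It is given by a Newton distance in the best linear coordinates, and the formula fails outside the tetrahedron. For any number of linear maps and Lebesgue exponents at most $2$, we also determine exactly when the decay is governed by the relative multiplicity of the phase. These results extend Xiao's planar theorem, up to a factor $\lambda^\eps$, and answer the question of Christ, Li, Tao and Thiele on optimal exponents in these ranges. The proof applies polynomial partitioning to limits of near-extremizers in phase space.
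\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rate of decay, as $\lambda\to\infty$, of the forms
\begin{equation}\label{general}
\Lambda(f_1,\dots,f_J)=\int_{\R^n}e^{i\lambda S(x)}a(x)\prod_{j=1}^Jf_j(\pi_jx)\,dx .
\end{equation}
Here $\pi_j:\R^n\to\R^{n_j}$ are linear surjections with $1\le n_j<n$, the phase $S$ is smooth and real, $a\in C_c^\infty$ is supported near $0$, and $\lambda\ge1$. The principal example is
\begin{equation}\label{tri}
\iint_{\R^d\times\R^d}e^{i\lambda S(x,y)}a(x,y)f_1(x)f_2(y)f_3(x+y)\,dx\,dy .
\end{equation}
We write $\|\Lambda\|$ for the norm on $L^{p_1}\times\dots\times L^{p_J}$, and put $u_j=1/p_j$ and $v_j=1-u_j$.

\subsection{Background}
For bilinear forms, H\"ormander \cite{H} found the sharp $L^2$ decay when the mixed Hessian is invertible. Phong and Stein \cite{PS} found it for all analytic phases in the plane, in terms of a Newton polygon.

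The general forms \eqref{general} were introduced by Christ, Li, Tao and Thiele \cite{CLTT}. A polynomial is \emph{degenerate} if it equals $\sum q_j\circ\pi_j$ for some polynomials $q_j$. Such a phase can be absorbed in the functions. The \emph{relative multiplicity} $\mult(S)$ is the least degree of a homogeneous term of the Taylor series of $S$ at $0$ which is not degenerate. We say that $S$ is of \emph{finite type} if there is such a term.

Building on Li's estimate \cite{Li} for $\mult(S)=3$, Xiao settled the planar trilinear case.

\begin{theorem}[Xiao \cite{X}]\label{xiao}
Let $d=1$ and $p_1=p_2=p_3=2$ in \eqref{tri}. If $S$ is analytic and of finite type, $a(0)\ne0$ and $\supp a$ is small, then $\|\Lambda\|\sim\lambda^{-1/(2\mult(S))}$ for large $\lambda$.
\end{theorem}

\subsection{Motivation}
Xiao singled out the problem of extending Theorem \ref{xiao} to degenerate phases in higher dimensions. It is a basic case of the problem, arising from \cite{CLTT}, of finding the optimal exponent for \eqref{general}. The planar proof resolves the singularities of the single function $\partial_x\partial_y(\partial_x-\partial_y)S$. For $d\ge2$ third order operators of this kind do not even detect nondegeneracy, as the phase $x_1y_2$ shows.

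Power decay with an unspecified exponent is known for \eqref{tri} by Christ and Oliveira e Silva \cite{CS}, and for several other families of maps by \cite{CLTT,C}. Niepla, O'Neill and Zeng \cite{NOZ} carried Li's $TT^*$ argument over to $\R^d$. Further sharp estimates are known in the plane \cite{GX,NOZ2}, and for coordinate projections under nondegeneracy conditions of Varchenko type \cite{GGX,GOX}. I know of no earlier formula for the exponent of \eqref{tri} with $d\ge2$ and an arbitrary phase.

\subsection{Results}
Say that $S$ has \emph{decay exponent} $\sigma$ if the following holds for all $a$ supported in some neighborhood of $0$ and all $\eps>0$. First, $\|\Lambda\|\lesssim_\eps\lambda^{-\sigma+\eps}$. Second, if $a(0)\neq0$, then $\|\Lambda\|\gtrsim_\eps\lambda^{-\sigma-\eps}$ for large $\lambda$. Set
\[
\kappa=n-\sum_j n_ju_j .
\]
The first theorem identifies the data for which the relative multiplicity gives the answer.

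\begin{theorem}\label{A}
Let $1\le p_j\le2$ and $\kappa>0$. The following are equivalent for \eqref{general}.
\begin{enumerate}[\rm(i)]
\item Every smooth phase of finite type has decay exponent $\kappa/\mult(S)$.
\item Every proper subspace $V\subsetneq\R^n$ satisfies
\begin{equation}\label{BL}
\dim V\le\sum_ju_j\dim\pi_jV .
\end{equation}
\end{enumerate}
\end{theorem}

For example, take $J$ linear functionals on $\R^n$, any $n$ of them independent, with $n<J<2n$. A subspace of dimension $t\ge1$ is annihilated by at most $n-t$ of them. Hence the theorem applies with $p_j=p$ whenever $J/n<p\le(J-1)/(n-1)$. For $J=2n-1$ the decay exponent on $L^2$ is $1/(2\mult(S))$ in every dimension. The case $n=2$ is that of Theorem \ref{xiao}.

For \eqref{tri} with $d\ge2$, condition \eqref{BL} fails on the subspaces $U\times U$, and a new invariant is needed. The following notation covers both forms. Let
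\[
X=(\R^d)^n,\qquad X_j=(\R^d)^{n_j},
\]
and let the matrix $\pi_j$ act from $X$ to $X_j$. A matrix $L\in GL_d(\R)$ acts on each entry of a point of $X$ or $X_j$, and commutes with $\pi_j$. Thus \eqref{general} is the case $d=1$, while \eqref{tri} is the case $n=2$, $n_j=1$, for which $\kappa=2-u_1-u_2-u_3$. A monomial on $X$ has \emph{multidegree} $\gamma\in\mathbb N^d$ if $\gamma_i$ is its total degree in the $i$-th coordinates of the $n$ entries.

\begin{definition}
Let $S_\gamma$ be the part of multidegree $\gamma$ of the Taylor series of $S$ at $0$. Call $\gamma$ \emph{active} if $S_\gamma$ is not degenerate. Let $\mathcal N(S)$ be the convex hull of the sets $\gamma+[0,\infty)^d$ with $\gamma$ active. The Newton distance and the \emph{relative height} of $S$ are
\[
\delta(S)=\inf\{t:(t,\dots,t)\in\mathcal N(S)\},\qquad h(S)=\sup_{U\in GL_d(\R)}\delta(S\circ U).
\]
\end{definition}

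This is a relative version of the linear height of Ikromov and M\"uller \cite{IM}. One has $\mult(S)/d\le h(S)\le\mult(S)$, so $h=\mult$ when $d=1$.

\begin{theorem}\label{B}
Consider \eqref{tri} with any $d\ge1$.
\begin{enumerate}[\rm(a)]
\item Let $1\le p_j\le\infty$ and $\kappa=2-\sum u_j>0$. Every smooth phase of finite type has decay exponent $\kappa/h(S)$ if and only if
\begin{equation}\label{tetra}
(d+1)\kappa\le2\min(v_1,v_2,v_3).
\end{equation}
\item On $L^2\times L^2\times L^2$, every smooth phase of finite type satisfies
\[
\|\Lambda\|\lesssim_\eps\lambda^{-\frac1{(d+1)h(S)}+\eps}
\]
when $\supp a$ is small. The number $1/(d+1)$ cannot be increased.
\end{enumerate}
\end{theorem}

The region \eqref{tetra} is a tetrahedron. Its base $\kappa=0$ is the triangle of Young's inequality, and its apex is
\[
p_1=p_2=p_3=\frac{3d+1}{2d},\qquad\text{where the decay exponent is}\qquad\frac2{(3d+1)h(S)} .
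\]
For $d=1$ the apex is Xiao's $L^2$ estimate. The upper bounds in both theorems are stable. They hold uniformly for all phases in a bounded subset of $C^\infty$ which are close to $S$ in $C^{N_0}$, where $N_0$ depends on $S$.

We prove the lower bounds and the necessity statements at once. Throughout, $\B$ is the closed unit ball of the relevant space.

\emph{The lower bound.} The maps $\pi_j$ have no common kernel. This is clear for \eqref{tri}, and it follows from \eqref{BL} applied to lines. Let $0<h'<h(S)$ and choose $U$ with $\delta(S\circ U)>h'$. By separation and a small perturbation, there are weights $\omega_i>0$ with $\sum\omega_i=1$ and $\omega\cdot\gamma\ge h'$ for every $\gamma$ active for $S\circ U$. Put $L=U\operatorname{diag}(s^{\omega_i})$ with $s$ small. Taylor's theorem gives polynomials $q_j$ such that
\[
S=\sum q_j\circ\pi_j+O(s^{h'})\qquad\text{on }\{x:\pi_jx\in L\B\text{ for all }j\}.
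\]
This set has measure comparable to $s^n$. Taking $s=c\lambda^{-1/h'}$ and $f_j=e^{-i\lambda q_j}\one_{L\B}$, we obtain $\|\Lambda\|\gtrsim\lambda^{-\kappa/h'}$.

\emph{Necessity of \eqref{BL}.} If $V$ violates \eqref{BL}, then
\[
\kappa':=\operatorname{codim}V-\sum u_j\operatorname{codim}\pi_jV<\kappa .
\]
Let $\ell\ne0$ be a functional vanishing on $V$. Choose $0\ne w_j\in\ker\pi_j$ and a functional $\ell'$, independent of $\ell$, with all $\ell'(w_j)\ne0$. The phase $S=\ell^k\ell'^J$ is not annihilated by $\prod\partial_{w_j}$, so $\mult(S)=k+J$.

Suppose that $\|\Lambda\|\lesssim\lambda^{-\sigma}$, where $0<\sigma<1$, $a\ge0$ and $a(0)>0$. Conjugation, and a Fourier expansion of the phase factor for $|\lambda|\le1$, give the bound $(1+|\lambda|)^{-\sigma}$ for all real $\lambda$. Integrating in $\lambda$ against the Fourier transform of a bump function yields
\[
\int_{|S|\le\eta}a\prod f_j\circ\pi_j\lesssim\eta^\sigma\prod\|f_j\|_{p_j}\qquad(f_j\ge0).
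\]
Let $f_j$ be the indicator of the $s$-neighborhood of $\pi_jV\cap\B$, and let $\eta\sim s^k$. As $s\to0$ we get $k\sigma\le\kappa'$. This contradicts (i) for large $k$.

\emph{Necessity of \eqref{tetra} and of the constant $1/(d+1)$.} Put $z=x+y$, and for $k\ge2$ let
\[
\phi(z)=z_d-z_1^2-\dots-z_{d-1}^2,\qquad S=x_1\phi(z)^k .
\]
Let $f_1,f_2$ be indicators of a small ball, and let $f_3$ be the indicator of the set $\B\cap\{|\phi|\le c\lambda^{-1/k}\}$. Then $\|\Lambda\|\gtrsim\lambda^{-v_3/k}$. Both assertions follow, by symmetry and by letting $k\to\infty$, from
\begin{equation}\label{hex}
h(S)\le\frac{2k}{d+1}+1 .
\end{equation}

To prove \eqref{hex}, take arbitrary linear coordinates. Then $S=\ell(x)\phi(z)^k$, and some coefficient $\ell_i$ is nonzero. If $z^{\gamma'}$ occurs in $\phi^k$ and $\gamma=\gamma'+e_i$, then $|\gamma|\ge3$, and $S_\gamma$ is nonzero and linear in $x$ for fixed $z$. It is therefore not a combination of $x^\gamma$, $(z-x)^\gamma$ and $z^\gamma$. Hence $\delta(S)\le kt+1$, where $t$ is the ordinary Newton distance of $\phi$. There are symmetric boxes of any small volume $s$ on which $|\phi|\lesssim s^t$. The odd and even parts of $\phi$ obey the same bound there. This forces $s\lesssim s^{t(d+1)/2}$, so $t\le2/(d+1)$.

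\subsection{Methods}
The upper bounds come from an estimate which is uniform over all polynomials of a given degree. We work in one of two settings.
\begin{enumerate}[(I)]
\item $d=1$, $1\le p_j\le2$, condition \eqref{BL} holds, and $\theta=\kappa>0$.
\item The maps are $x$, $y$, $-x-y$ on $\R^d\times\R^d$, all $p_j$ equal $p\in(3/2,2]$, and
\[
0<\theta\le\kappa,\qquad(d+1)\theta\le2v .
\]
Here $u=1/p$, $v=1-u$ and $\kappa=2-3u=3v-1$.
\end{enumerate}
In both settings let $\tau=\kappa-\theta\ge0$, and fix $C_0$ such that $|x|\le C_0$ whenever all $|\pi_jx|\le3$. For a polynomial $P$ on $X$, let $\Pi P$ be its component orthogonal to the degenerate polynomials, in the inner product of Section \ref{poly}. Put
\begin{gather*}
I_P(f)=\int_Xe^{iP}\prod f_j\circ\pi_j,\qquad P_{c,L}=\Pi\big(P(c+L\,\cdot)\big),\\
\beta(P)=\sup\{|\det L|:\ |c|\le2C_0,\ \|L\|\le1,\ \|P_{c,L}\|\le1\}.
\end{gather*}

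\begin{theorem}\label{C}
Assume {\rm(I)} or {\rm(II)}, and let $0<\eps<\theta$. For all real polynomials $P$ of degree at most $N$ and all $f_j$ supported in $\B$,
\[
|I_P(f)|\le C_{N,\eps}\,\beta(P)^{\theta-\eps}\prod\|f_j\|_{p_j}.
\]
\end{theorem}

The proof has two ingredients:
\begin{enumerate}[(1)]
\item an algorithm which passes from an ellipsoid to a smaller one as long as the phase oscillates strongly;
\item a vanishing theorem for the limit objects which would exist if one step of the algorithm failed.
\end{enumerate}
Several tools are borrowed. The limits are modeled on the microlocal defect measures of G\'erard \cite{Ge} and Tartar \cite{T}. The norms are Feichtinger's amalgam norms (see \cite{Gr}), and a different time-frequency decomposition was applied to multilinear oscillatory integrals in \cite{GU}. Polynomial partitioning is due to Guth and Katz \cite{GK}. In Section \ref{curved} we use a broad--narrow division in the manner of Bourgain and Guth \cite{BG}, and a greedy selection of heavy plates similar to the selection of tubes in \cite{O}.

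\subsection*{Concluding remarks}
Unlike Theorem \ref{xiao}, our bounds lose a factor $\lambda^\eps$. For $d\ge2$, Theorem \ref{B}(b) is the best bound of its form, but it does not give the $L^2$ exponent of each individual phase. The method needs $p_j\le2$, so it does not reach planar forms with four or more functions.

Section \ref{prelim} collects tools, and Section \ref{ideas} explains the argument on examples. Section \ref{alg} contains the algorithm and derives all upper bounds from the vanishing theorem, which is proved in Section \ref{vanish}.

\section{Preliminary}\label{prelim}

\subsection{Polynomials}\label{poly}
We use the Fischer inner product, in which monomials are orthogonal and $\|x^\alpha\|^2=\alpha!$. It is invariant under $O(d)$. The degenerate polynomials are preserved by translations and by $GL_d$. Hence $\Pi$ respects multidegrees and commutes with $O(d)$. We call $P$ \emph{reduced} if $P=\Pi P$. For $w\in\R^d$, let $\nabla_wP$ be the tuple of the derivatives of $P$ in the direction $w$ in each entry. Then
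\begin{equation}\label{fischer}
\|\nabla_{e_i}P\|^2=\sum_\gamma\gamma_i\|P_\gamma\|^2 .
\end{equation}

\begin{lemma}\label{split}
A polynomial of degree at most $N$ can be written as $P=\Pi P+\sum q_j\circ\pi_j$ in such a way that, for every $w\in\R^d$,
\[
\|\nabla_w\Pi P\|+\sum\|\nabla_wq_j\|\lesssim_N\|\nabla_wP\| .
\]
\end{lemma}

\begin{proof}
Take the tuple $(q_j)$ which minimizes $\sum\|q_j\|^2$. It depends linearly on $P$, respects multidegrees and commutes with $O(d)$. Rotate $w$ to a multiple of $e_1$ and use \eqref{fischer}.
\end{proof}

\begin{lemma}\label{jets}
Let $h=h(S)<\infty$. There are $N_0$ and $c_0>0$ with the following property. If the $N_0$-jet at $0$ of a polynomial $G$ is within $c_0$ of that of $S$, then $\|\Pi(G\circ L)\|\ge c_0|\det L|^h$ whenever $\|L\|\le1$.
\end{lemma}

\begin{proof}
Write $L=U\operatorname{diag}(r)U'$ with $U,U'\in O(d)$ and $0<r_i\le1$. Then
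\[
\|\Pi(G\circ L)\|^2=\sum_\gamma r^{2\gamma}\|\Pi(G\circ U)_\gamma\|^2 .
\]
For $U_0\in O(d)$, the point $(h,\dots,h)$ dominates a convex combination of finitely many $\gamma$ active for $S\circ U_0$. The largest of the corresponding $r^\gamma$ is at least $|\det L|^h$. For these $\gamma$, the norms $\|\Pi(G\circ U)_\gamma\|$ stay bounded below when $U$ is near $U_0$ and the jet of $G$ is near that of $S$. Finitely many such neighborhoods cover $O(d)$.
\end{proof}

\subsection{The dual inequality}
Let $K=\{(\xi_j)\in\prod X_j:\sum\pi_j^*\xi_j=0\}$. The next lemma is a form of the duality for Brascamp--Lieb data studied in \cite{BJ}.

\begin{lemma}\label{dual}
Assume {\rm(I)}. If the subspaces $K_j\subset X_j$ are not all zero, then
\[
\kappa+\dim\Big(K\cap\prod K_j\Big)\le\sum v_j\dim K_j .
\]
In particular $v_j\ge\kappa$, so $p_j>1$.
\end{lemma}

\begin{proof}
The space $V=(\sum\pi_j^*K_j)^\perp$ is proper. Its dimension is $n-\sum\dim K_j+\dim(K\cap\prod K_j)$, and $\dim\pi_jV\le n_j-\dim K_j$. Apply \eqref{BL}.
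\end{proof}

In both settings, therefore, every subspace $K'\subset K$ satisfies $\dim K'\le\sum v_j\dim K_j'$, where $K'_j$ are its projections. In (II) this is just $3v\ge1$. By \cite[Theorem 2.5]{BCCT}, this condition implies
\begin{equation}\label{bcct}
\int_K\prod|\phi_j(\xi_j)|\lesssim\prod\|\phi_j\|_{\ell^{p_j'}(L^\infty)},
\end{equation}
where the norm on the right is the $\ell^{p_j'}$ norm of the suprema over unit cubes.

\subsection{Amalgam norms}
Fix $j$ and omit it from the exponents. Let $m=\dim X_j$, and let $\varphi\in C_c^\infty(\B)$ be real and radial with $\int\varphi^2=1$. For $W\in GL_d$, let $\Delta$ be its Jacobian on $X_j$. For $\psi\in C_c^\infty(\B)$ define
\begin{align*}
\V f(y,\xi)&=\Delta^{-u}\int f(z)\varphi(W^{-1}(z-y))e^{-iz\cdot\xi}\,dz,\\
\E^\psi F(z)&=(2\pi)^{-m}\Delta^{-v}\iint F(y,\xi)\psi(W^{-1}(z-y))e^{iz\cdot\xi}\,dy\,d\xi .
\end{align*}
With $\E=\E^\varphi$ we have $\E\V f=f$. Put $\|F\|=\|F\|_{L^p_yL^{p'}_\xi}$, the norm in $\xi$ being taken first, and $\|f\|_W=\|\V f\|$. This norm is invariant under translation and modulation, and
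\[
\|f\circ L\|_{L^{-1}W}=|\det L|^{-n_ju}\|f\|_W .
\]

\begin{lemma}\label{norms}
The following hold uniformly in $W$.
\begin{enumerate}[\rm(a)]
\item $\|\E^\psi F\|_W\lesssim_\psi\|F\|$.
\item $\|\hat f\|_{p'}\lesssim\|f\|_W\lesssim\|f\|_p$.
\item Suppose that on $2\B$ the function $s\mapsto g(y+Ws)$ is a character times a function bounded in $C^{m+1}$. Then $\|\V(gf)(y,\cdot)\|_{p'}\lesssim\|\V f(y,\cdot)\|_{p'}$.
\item If $\|W'^{-1}W\|\lesssim1$, then $\|f\|_{W'}\lesssim\|f\|_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling we may take $W=I$. The kernel of $\V\E^\psi$ is dominated by an integrable function of $(y-y',\xi-\xi')$, which gives (a).

The second inequality in (b) is Hausdorff--Young for each $y$. The map $F\mapsto\widehat{\E F}$ is bounded from $L^1_yL^\infty_\xi$ to $L^\infty$ and from $L^2$ to $L^2$. Interpolation gives the first inequality.

In (c), $\V(gf)(y,\cdot)$ is the convolution of $\V f(y,\cdot)$ with a function bounded in $L^1$.

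For (d), apply (b) and (c) with $g=\varphi(W'^{-1}(\cdot-y'))$ to get
\[
\|\widehat{gf}\|_{p'}^p\lesssim\int_{y'+CW'\B}\|\V f(y,\cdot)\|_{p'}^p\,dy .
\]
Integrate in $y'$ and divide by the Jacobian of $W'$.
\end{proof}

\begin{lemma}\label{base}
If $P$ has bounded degree and norm, then $|I_P(f)|\lesssim\prod\|f_j\|_W$ for all $W$ and all $f_j\in C_c^\infty(\B)$.
\end{lemma}

\begin{proof}
Cut off $e^{iP}$ outside $|x|\le C_0$ and expand it in a Fourier integral. Each character of $X$ is a product of characters of the $\pi_jx$, so we may take $P=0$. Then $I_0(f)=c\int_K\prod\hat f_j$. Since $f_j$ has bounded support, $\|\hat f_j\|_{\ell^{p_j'}(L^\infty)}\lesssim\|\hat f_j\|_{p_j'}$. Use \eqref{bcct} and Lemma \ref{norms}(b).
\end{proof}

\subsection{Polynomial partitioning}
All algebraic sets and Zariski closures are real. We use two known facts.
\begin{enumerate}[(P1)]
\item For a Borel probability measure on $\R^s$ and $D\ge1$, there is a nonzero polynomial $g$ of degree $O_s(D)$ such that each component of $\{g\ne0\}$ has measure at most $D^{-s}$.
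\item Let $Y\subset\R^m$ have dimension at most $t$ and be defined by polynomials of degree at most $D_0$. If $\deg g\le D$, then $Y\setminus\{g=0\}$ has $O_{m,D_0}(D^t)$ components.
\end{enumerate}
For (P2) see \cite{BB}. Statement (P1) is proved in \cite{GK} for finite sets. That proof applies to measures, because the polynomial ham sandwich theorem holds for finite Borel measures in the form that each open side carries at most half of each measure. To see this, mollify the measures and take a limit of normalized bisecting polynomials.

\section{Ideas and examples}\label{ideas}

This section is not used in the proofs. Suppose that $P=\lambda Q$ with $\lambda$ large. Wave packets with positions $x_j$ and frequencies $\lambda\xi_j$ interact only near
\begin{equation}\label{LQ}
\mathcal L_Q=\Big\{(x_j,\xi_j)_j:\ x_j=\pi_jx\ \text{ and }\ \nabla Q(x)+\sum\pi_j^*\xi_j=0\ \text{ for some }x\in X\Big\}.
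\end{equation}
Assume that the interaction lives on a variety $Y\subset\mathcal L_Q$ with projections $Y_j$. Partition each $Y_j$ by a polynomial of degree $D$. About $D^{\dim Y}$ tuples of cells interact, and the $L^2$ norm of $f_j$ on a cell is about $D^{-\dim Y_j/2}$. So if $2\dim Y\le\sum\dim Y_j$, we can localize to balls of radius $1/D$ at a bounded cost. It remains to classify the varieties which violate this inequality.

\begin{example}
In the setting of Theorem \ref{xiao}, a violation requires $Y$ to lie over the whole plane and each $Y_j$ to be a graph $\xi_j=\xi_j(x_j)$. Then $Q$ is degenerate. Thus one can localize until the phase is degenerate up to $O(1)$, which happens at a scale at most $\lambda^{-1/\mult(S)}$. The singularities of the phase never have to be resolved.
\end{example}

\begin{example}
For \eqref{tri} with $d\ge2$ there are other violations. Some have a linear structure, and then we cut only in suitable directions. In the remaining one, $x+y$ lies on a curved hypersurface. There we cut into tangent plates, and this produces the condition \eqref{tetra}.

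As an instance of the final formula, let $S=\Phi(x-y)$, where $\Phi$ is a form of degree $k\ge3$ with nonzero discriminant. The active multidegrees are the exponents occurring in $\Phi$. If $h(S)>k/d$, a one-parameter subgroup of $SL_d$ would contract $\Phi$ to $0$, which the discriminant forbids. So $h(S)=k/d$, and the decay exponent in \eqref{tetra} is $\kappa d/k$.
\end{example}

\section{An algorithm of localization in phase space}\label{alg}

Assume (I) or (II), and fix $N$ and $0<\eps<\theta$. Let $A\ge1$ be a parameter. For a reduced polynomial $P$, define a positive definite matrix $W_P$ by
\[
|W_P^{-1}w|^2=A^2|w|^2+A^{-2}\|\nabla_wP\|^2 .
\]
Let $M(P)$ be the best constant in
\[
|I_P(f)|\le M(P)\prod\|f_j\|_{W_P},\qquad f_j\in C_c^\infty(\B).
\]
It is positive, and it is finite by Lemma \ref{base}. Until the end of Part I, implicit constants do not depend on $A$ or $P$.

\begin{lemma}\label{rescale}
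Let $|c|\le C_0$, $\|L\|\le1$ and $\|L^{-1}W_P\|\lesssim1/A$. If the smooth functions $f_j$ are supported in $\pi_jc+L\B$, then
\[
|I_P(f)|\lesssim|\det L|^\kappa M(P_{c,L})\prod\|f_j\|_{W_P}.
\]
\end{lemma}

\begin{proof}
Changing variables produces the factor $|\det L|^\kappa$, the phase $\tilde P=P(c+L\,\cdot)$ and the matrix $\tilde W=L^{-1}W_P$. For $w\in\tilde W\B$ we have $|w|\lesssim1/A$ and $\|\nabla_w\tilde P\|\lesssim A$. Write $\tilde P=P_{c,L}+\sum q_j\circ\pi_j$ as in Lemma \ref{split}.

On bounded sets, the derivatives of $q_j$ of order $k\ge2$ along $\tilde W\B$ are $O(A^{2-k})=O(1)$. By Lemma \ref{norms}(c), the factors $e^{iq_j}$ can be absorbed in the functions at a bounded cost. Moreover $\|\nabla_wP_{c,L}\|\lesssim A$ for $w\in\tilde W\B$, so $\|W_{P_{c,L}}^{-1}\tilde W\|\lesssim1$. Lemma \ref{norms}(d) completes the proof.
\end{proof}

\subsection{Part I: A single step}

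\begin{proposition}\label{step}
There is an $A$ such that every reduced real $P$ of degree at most $N$ with $\|P\|\ge A^3$ satisfies
\[
M(P)\le\sup\{|\det L|^{\theta-\eps}M(P_{c,L}):\ |c|\le C_0,\ \|L\|\le1/2\}.
\]
\end{proposition}

We deduce this from the following vanishing theorem. By the kernel theorem, the form $T$ in it defines a compactly supported distribution on $\prod(X_j\times X_j)$.

\begin{theorem}\label{V}
Assume {\rm(I)} or {\rm(II)}. Let $Q$ be a real polynomial on $X$ such that
\begin{equation}\label{essential}
\nabla_w(Q+q)\ne0\quad\text{for all }w\in\R^d\setminus\{0\}\text{ and all degenerate }q .
\end{equation}
Let $\nu_j$ be compactly supported probability measures on $X_j\times X_j$ with first marginals $\mu_j$. Let $T$ be a bounded multilinear form on $\prod L^{p_j'}(\nu_j)$ with the following properties.
\begin{enumerate}[\rm(T1)]
\item Let $L\in GL_d$, and let $E_j\subset G_j\times X_j$ be Borel sets, with each $G_j$ contained in a translate of $L\B$. If $|b_j|\le\one_{E_j}$, then
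\[
|T(b)|\lesssim|\det L|^{\tau+\eps}\prod\nu_j(E_j)^{v_j}\mu_j(G_j)^{u_j-v_j}.
\]
\item $\supp T$ is contained in the set $\mathcal L_Q$ of \eqref{LQ}.
\end{enumerate}
Then $T=0$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{step}]
Suppose that for each $A\in\mathbb N$ there is a counterexample $P$. Write $\lambda=\|P\|\ge A^3$, $W=W_P$ and $M=M(P)$. We let $A\to\infty$ along subsequences.

\emph{Step 1: a bound on ellipsoids.} Let $\|L\|\lesssim1$ and $\|L^{-1}W\|\lesssim1/A$. If each $f_j$ is supported both in $3\B$ and in a translate of $L\B$, then
\begin{equation}\label{star}
|I_P(f)|\lesssim|\det L|^{\tau+\eps}M\prod\|f_j\|_W .
\end{equation}
Indeed, choose $\eta\sim1$ with $\|\eta L\|\le1/2$. Using Lemma \ref{norms}(c), cut each $f_j$ smoothly into $O(1)$ pieces supported in translates of $\frac\eta2L\B$. If a tuple of pieces contributes, there is a point $c$ with each $\pi_jc$ in the support of the $j$-th piece. Lemma \ref{rescale} applies to $c$ and $\eta L$. Since $P$ is a counterexample, $M(P_{c,\eta L})\le|\det\eta L|^{\eps-\theta}M$, and \eqref{star} follows.

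We have $\|W\|\le1/A$ and $\|W^{-1}\|\lesssim\lambda/A$. So for each coordinate $\alpha$, the definition of $\E^\psi$ gives
\begin{equation}\label{calculus}
z_\alpha\E^\psi F=\E^\psi(y_\alpha F)+\text{error},\qquad
(i\lambda)^{-1}\partial_\alpha\E^\psi F=\E^\psi(\lambda^{-1}\xi_\alpha F)+\text{error}.
\end{equation}
Each error is a linear combination, with coefficients $O(1/A)$, of terms $\E^{\psi'}F$ with fixed functions $\psi'$.

\emph{Step 2: bounded frequencies.} Choose $f_j\in C_c^\infty(\B)$ with $\|f_j\|_W=1$ and $|I_P(f)|\ge M/2$. For an integer point $m\in X_j$, let $F_{j,m}$ be the restriction of $\V f_j$ to the set where $\xi/\lambda$ lies in the unit cube at $m$. Put $\alpha_j(m)=\|F_{j,m}\|$. Since $p_j\le p_j'$, Minkowski's inequality gives $\|\alpha_j\|_{\ell^{p_j'}}\le1$.

The function $g=e^{-i\lambda m\cdot z}\E F_{j,m}$ is supported in $3\B$. By \eqref{calculus} and Lemma \ref{norms}(a), any fixed monomial times any fixed power of $\lambda^{-1}\partial$, applied to $g$, has $W$-norm $O(\alpha_j(m))$. Integration by parts and \eqref{star} with $L=3I$ now give, for every $k$,
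\[
|I_P(\E F_{1,m_1},\dots,\E F_{J,m_J})|\lesssim_kM\Big(1+\Big|\sum\pi_j^*m_j\Big|\Big)^{-k}\prod\alpha_j(m_j).
\]
By \eqref{bcct}, the sum of $\prod\alpha_j(m_j)$ over the tuples with $\sum\pi_j^*m_j$ in any given unit ball is $O(1)$. Hence the tuples with $|\sum\pi_j^*m_j|>C$ contribute at most $M/4$ when $C$ is large. Among the others, there is one whose contribution is at least $cM\prod\alpha_j(m_j)>0$.

This tuple lies within $O(1)$ of a point $(\zeta_j)\in K$, and modulation by $e^{-i\lambda\zeta_j\cdot z}$ does not change $I_P$. After normalizing, we obtain functions $F_j$, supported where $|y|\le2$ and $|\xi|\lesssim\lambda$, such that
\begin{equation}\label{nontrivial}
\|F_j\|=1,\qquad|I_P(\E F_1,\dots,\E F_J)|\gtrsim M .
\end{equation}

\emph{Step 3: the limit.} We may assume that $P/\lambda\to Q$. The limit is reduced and nonzero, hence not constant. After a rotation, $\{w:\nabla_wQ=0\}=\{0\}\times\R^{d-d'}$ with $d'\ge1$. A prime will denote the first $d'$ coordinates of each entry. Then $Q$ is a function of $x'$. By Lemma \ref{split} it satisfies \eqref{essential} in dimension $d'$. Setting (I) or (II) persists with $d'$ in place of $d$.

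For $w\in AW\B$ we have $|w|\le1$ and $\|\nabla_w(P/\lambda)\|\le1/A$. Consequently
\begin{equation}\label{thin}
\sup\{|w'|:w\in AW\B\}\to0 .
\end{equation}
For continuous functions $b_j$, evaluated at $(y',\xi'/\lambda)$, put
\[
T_A(b)=M^{-1}I_P\big(\E(b_1F_1),\dots,\E(b_JF_J)\big).
\]
Let $\nu_j^A$ be the image under $(y,\xi)\mapsto(y',\xi'/\lambda)$ of the probability measure
\[
|F_j(y,\xi)|^{p_j'}\,\|F_j(y,\cdot)\|_{p_j'}^{p_j-p_j'}\,dy\,d\xi ,
\]
and let $\mu_j^A$ be its first marginal. If $b$ vanishes outside $G\times X_j$, H\"older's inequality in $y$ gives
\begin{equation}\label{holder}
\|bF_j\|\le\|b\|_{L^{p_j'}(\nu_j^A)}\,\mu_j^A(G)^{u_j-v_j}.
\end{equation}
By \eqref{star} and Lemma \ref{norms}(a), $|T_A(b)|\lesssim\prod\|b_j\|_{L^{p_j'}(\nu_j^A)}$. Along a subsequence, $\nu_j^A\to\nu_j$ weakly and $T_A(b)\to T(b)$ for all continuous $b$. The form $T$ extends boundedly to $\prod L^{p_j'}(\nu_j)$, and $T(1,\dots,1)\ne0$ by \eqref{nontrivial}.

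To check (T1), fix $L'\in GL_{d'}$. Since the supports are bounded, we may truncate its singular values and assume $\|L'\|\lesssim1$. Put $L=3(L'\oplus I)$. By \eqref{thin}, for large $A$ we have $\|L^{-1}W\|\le1/A$, and each $\E(b_jF_j)$ is supported in a translate of $L\B$. Thus \eqref{star} and \eqref{holder} give (T1) for continuous $b_j$ and compact $E_j,G_j$, with a constant independent of $L'$. The general case follows by approximating $b_j$ in $L^{p_j'}(\nu_j)$ by continuous functions supported in small neighborhoods of compact subsets of $E_j$.

To check (T2), write $x$ as a linear function of $(\pi_jx)_j$ by means of a left inverse of the matrix $(\pi_j)_j$. Let $g_j=\E(b_jF_j)$, and let $\partial$ be a derivative in a coordinate of $x'$. In the identity
\[
(i\lambda M)^{-1}\int\partial\Big(e^{iP}\prod g_j\circ\pi_j\Big)=0 ,
\]
use \eqref{calculus} to move all coordinates and derivatives onto the $b_j$. By \eqref{star} the errors are $O(1/A)$. In the limit, $T$ is annihilated by the components of $\nabla Q(x)+\sum\pi_j^*\xi_j$. In the same way it is annihilated by the linear relations among the $\pi_jx$. This proves (T2).

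Theorem \ref{V} in dimension $d'$ now gives $T=0$, a contradiction.
\end{proof}

\subsection{Part II: Iterations}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume that $P$ is reduced and that $f_j\in C_c^\infty(\B)$. Fix $A$ as in Proposition \ref{step}, and apply that proposition repeatedly until the phase has norm less than $A^3$. Note that $(P_{c,L})_{c',L'}=P_{c+Lc',LL'}$. After $k$ steps we have $|c|\le2C_0$ and $\|L\|\le2^{-k}$, so $\|P_{c,L}\|\lesssim2^{-k}\|P\|$. Every branch therefore stops within a number of steps bounded in terms of $P$.

At the end of a branch, $M(P_{c,L})\lesssim_A1$ by Lemma \ref{base}. Also $\|P_{c,A^{-3}L}\|\le1$, so $|\det L|\le A^{3d}\beta(P)$. Hence $M(P)\lesssim\beta(P)^{\theta-\eps}$, and Lemma \ref{norms}(b) finishes the proof.
\end{proof}

\subsection{Smooth phases}

\begin{proof}[Proof of the upper bounds in Theorems \ref{A} and \ref{B}]
Let $\tilde S$ be a smooth phase whose $N_0$-jet at every point of $\supp a$ is within $c_0/2$ of the jet of $S$ at $0$, with $N_0,c_0$ as in Lemma \ref{jets}. This includes $\tilde S=S$ if $\supp a$ is small.

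Put $s=\lambda^{-\eps}$, and cut $a$ smoothly into $O(s^{-nd})$ pieces supported in balls of radius $cs$, with $c$ small. Rescale one of them by $x\mapsto x_0+sx$, where $x_0\in\supp a$. Let $P$ be the Taylor polynomial of $\lambda\tilde S(x_0+sx)$ of a degree $N\ge\max(N_0,nd,1/\eps)$. The remainder is bounded in $C^{nd+1}$. We include it in the amplitude, and remove the amplitude by a Fourier expansion as in Lemma \ref{base}.

For large $\lambda$, Lemma \ref{jets} gives $\|P_{c,L}\|\gtrsim\lambda|\det(sL)|^{h(S)}$ whenever $|c|\le2C_0$ and $\|L\|\le1$. So $\beta(P)\lesssim s^{-d}\lambda^{-1/h(S)}$. Theorem \ref{C} and summation over the pieces yield
\[
\|\Lambda\|\lesssim\lambda^{-\theta/h(S)+O(\eps)} .
\]
Setting (I) gives Theorem \ref{A}. Setting (II) with $p=2$ and $\theta=1/(d+1)$ gives Theorem \ref{B}(b). With $p=(3d+1)/(2d)$ and $\theta=\kappa=2/(3d+1)$, it gives the apex of \eqref{tetra}. Since $\kappa$ is affine in $(u_j)$, multilinear interpolation with Young's inequality gives the rest of the tetrahedron.
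\end{proof}

\section{Proof of Theorem \ref{V}}\label{vanish}

Suppose that a nonzero form satisfies (T1) and (T2). Approximation from compact subsets shows that, for Borel sets $E_j$,
\begin{equation}\label{miss}
T(b)=0\quad\text{if }|b_j|\le\one_{E_j}\text{ and }\textstyle\prod E_j\text{ does not meet }\supp T .
\end{equation}
The hypotheses on $T$ are preserved if one argument is multiplied by a fixed bounded Borel function. By Fourier expansion, they are also preserved if the distribution $T$ is multiplied by a smooth function.

Among all nonzero forms satisfying the hypotheses, choose one for which the Zariski closure $Y$ of $\supp T$ is minimal. Then $Y$ is irreducible, since otherwise a smooth cutoff would produce a smaller closure. Call $\{g=0\}$ a \emph{wall} if $g$ is a polynomial in a single pair $(x_j,\xi_j)$ which does not vanish identically on $Y$. By minimality,
\begin{equation}\label{walls}
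T(b)=0\quad\text{if some }b_j\text{ vanishes outside a wall.}
\end{equation}

For a polynomial map $\Phi$ on $Y$, let $\dim[\Phi]$ be the dimension of the Zariski closure of $\Phi(Y)$. It equals the generic rank of $d\Phi$ on $Y$, and also the largest number of components of $\Phi$ that are algebraically independent on $Y$. Let $Z\subset X$, $Z_j$ and $Y_j$ be the Zariski closures of the images of $Y$ under $x$, $x_j$ and $(x_j,\xi_j)$. They are irreducible. Put
\[
k=\dim Y-\dim Z,\qquad k_j=\dim Y_j-\dim Z_j .
\]
A linear map $\ell:\R^d\to\R^r$ acts on $X$ and $X_j$ entry by entry.

\begin{lemma}\label{count}
For every linear surjection $\ell:\R^d\to\R^r$ with $r\ge1$,
\begin{equation}\label{phys}
\dim[\ell x]>r\tau+\sum u_j\dim[\ell x_j].
\end{equation}
If $Z=X$, then also
\begin{equation}\label{freq}
d\theta+k>\sum v_jk_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $s_j=\dim[\ell x_j]$. Choose $s_j$ components of $\ell x_j$ that are algebraically independent on $Y$, and apply (P1) to the corresponding image of $\mu_j$. Add a generic grid of $O(D)$ hyperplanes in the variable $\ell x_j$. This gives a wall of degree $O(D)$. The cells of its complement, inside a fixed cube containing the support, have mass $O(D^{-s_j})$ and diameter $O(1/D)$ in $\ell x_j$.

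By (P2), only $O(D^{\dim[\ell x]})$ tuples of cells meet $Y$. For $|b_j|\le1$, we obtain from \eqref{miss}, \eqref{walls} and (T1) that
\[
|T(b)|\lesssim D^{\dim[\ell x]-r(\tau+\eps)-\sum u_js_j}.
\]
If \eqref{phys} failed, letting $D\to\infty$ would give $T=0$.

For \eqref{freq}, take $\ell=I$ and add a wall in $(x_j,\xi_j)$ whose cells have $\nu_j$-mass at most $D^{-\dim Y_j}$. There are $O(D^{nd+k})$ tuples meeting $Y$, and each contributes $O(D^{-d(\tau+\eps)-\sum(u_jn_jd+v_jk_j)})$. The total exponent is $d\theta+k-\sum v_jk_j-d\eps$, and it cannot be negative.
\end{proof}

The following three propositions exclude all cases, and so prove Theorem \ref{V}.

\begin{proposition}\label{p1}
Setting {\rm(I)} cannot occur.
\end{proposition}

\begin{proposition}\label{p2}
Setting {\rm(II)} with $Z=X$ cannot occur.
\end{proposition}

\begin{proposition}\label{p3}
Setting {\rm(II)} with $Z\ne X$ cannot occur.
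\end{proposition}

In (II) we identify $X$ with $\{x_1+x_2+x_3=0\}$. The hypotheses are then symmetric in the three indices. We shall often use that $d\theta<2v\le1$.

\subsection{Proof of Proposition \ref{p1}}
If $Z\ne X$, then \eqref{phys} says that a generic tangent space of $Z$ violates \eqref{BL}. So $Z=X$.

At a generic point of $Y$, let $K_j$ be the space of tangent vectors to $Y_j$ with $dx_j=0$. It has dimension $k_j$. The tangent vectors to $Y$ with $dx=0$ form a $k$-dimensional subspace of $K\cap\prod K_j$. Comparing \eqref{freq} with Lemma \ref{dual}, we see that all $K_j$ vanish.

Thus, near some point $x^0$, each $\xi_j$ is an analytic function of $\pi_jx$ on $Y$, and
\[
(x-x^0)\cdot\nabla Q(x)=-\sum_j\pi_j(x-x^0)\cdot\xi_j(\pi_jx).
\]
Compare homogeneous terms at $x^0$ and use Euler's identity. It follows that $Q$ is degenerate, contrary to \eqref{essential}. \qed

\subsection{Proof of Proposition \ref{p2}}
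Write $x=x_1$, $y=x_2$ and $G=(\nabla_x-\nabla_y)Q$. On $\mathcal L_Q$ we have
\[
\xi_2=\xi_1+G(x,y),\qquad\xi_3=\xi_1+\nabla_xQ(x,y).
\]
Hence $k_j\ge k$ for each $j$. Put $e=\sum(k_j-k)$. Since $3v=1+\kappa\ge1+\theta$, inequality \eqref{freq} gives
\begin{equation}\label{dk}
(d-k)\theta>ve .
\end{equation}
So $k<d$ and $e\le1$. We may assume that $k_1=k_2=k$.

\emph{The shape of $Y$.} In the coordinates $(x,\xi_1,y)$ on $\mathcal L_Q$, the set $Y$ lies in the irreducible set $Y_1\times\R^d$, which has the same dimension. So the two are equal. The same holds with the indices $1$ and $2$ exchanged. Therefore the fibers satisfy $Y_2(y)=Y_1(x)+G(x,y)$ for all $x,y$. With $\Xi=Y_2(0)$, it follows that $Y$ is parametrized by $(x,y,\zeta)\in X\times\Xi$ through
\[
\xi_1=\zeta-G(x,0).
\]
It also follows that $\Xi$ is invariant under translation by each vector
\[
G(x,y)-G(x,0)-G(0,y)+G(0,0).
\]
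Being algebraic, $\Xi$ is invariant under the span $U$ of these vectors. Thus $r:=\dim U\le\dim\Xi=k$.

Let $\partial_x^w=w\cdot\nabla_x$, $\partial_y^w=w\cdot\nabla_y$ and $D^w=\partial_x^w-\partial_y^w$. By the definition of $U$,
\begin{equation}\label{separate}
\nabla_x\nabla_yD^wQ=0\qquad(w\in U^\perp).
\end{equation}
Define an alternating form, depending on $(x,y)$, by
\[
\Omega(a,w)=(\partial_x^a\partial_y^w-\partial_y^a\partial_x^w)Q
=(\partial_x^wD^a-\partial_x^aD^w)Q=(\partial_y^wD^a-\partial_y^aD^w)Q .
\]
By \eqref{separate}, $\Omega(a,w)$ is constant in $(x,y)$ when $a,w\in U^\perp$. We claim that
\begin{equation}\label{nonull}
\text{if }w\in U^\perp\text{ and }\Omega(\cdot,w)\text{ vanishes identically, then }w=0 .
\end{equation}
Indeed, let $b=\nabla_x\partial_y^wQ=\nabla_y\partial_x^wQ$. By \eqref{separate},
\[
\partial_{y_i}b_l=\partial_{y_i}\partial_{x_l}\partial_x^wQ=\partial_{x_l}b_i=\partial_{x_i}b_l ,
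\]
where the subscripts denote coordinates. So $b=(\nabla\psi)(x+y)$ for a polynomial $\psi$. If $w\ne0$, choose a polynomial $\chi$ with $w\cdot\nabla\chi=\psi$, and put $Q'=Q-\chi(x+y)$. Then $\partial_x^wQ'$ depends only on $x$, and $\partial_y^wQ'$ only on $y$. Subtracting primitives of these two functions contradicts \eqref{essential}. This proves \eqref{nonull}.

\emph{The third projection.} Let $\zeta$ be a nonsingular point of $\Xi$, and let $\mathcal H=(T_\zeta\Xi)^\perp$. This is a subspace of $U^\perp$ of dimension $d-k>0$. Move $(x,y)$ in the direction $(a,-a)$ with $\zeta$ fixed. For $w\in U^\perp$, \eqref{separate} shows that the derivative of $w\cdot\xi_3$ is
\[
-\partial_x^aD^wQ+D^a\partial_x^wQ=\Omega(a,w).
\]
Hence the kernel of the differential of $(x_3,\xi_3)$ on $Y$ is identified with
\[
\{a\in\R^d:\Omega(a,w)=0\text{ for all }w\in\mathcal H\}.
\]
This kernel has dimension at least $\dim Y-\dim Y_3=d-e$. So $\Omega$ has rank at most $e$ on $\R^d\times\mathcal H$, at every $(x,y)$. By \eqref{nonull}, $e=1$. Now \eqref{dk} gives $d-k>(d+1)/2$, and therefore
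\begin{equation}\label{smallr}
\dim\mathcal H\ge2,\qquad r\theta\le k\theta<v .
\end{equation}

Next, $\Omega$ vanishes on $U^\perp\times\mathcal H$. Otherwise $\Omega(a,\cdot)$ would be a nonzero constant functional on $\mathcal H$ for some $a\in U^\perp$. Take $w\ne0$ in its kernel. Since the rank is at most one, $\Omega(\cdot,w)$ would vanish identically, contrary to \eqref{nonull}. In particular $U^\perp\ne\R^d$, so $r\ge1$.

Let $\ell:\R^d\to\R^r$ have kernel $U^\perp$. We have shown that the differential of $(x_3,\xi_3,\ell x_1)$ has a kernel of dimension at least $d-r$. Thus
\[
\dim[x_3,\xi_3,\ell x_1]\le d+k+r=\dim Y_3+r-1 .
\]
Write $q=(x_3,\xi_3)$. There is then a polynomial $g(q,s)$, not identically zero on $Y_3\times\R^r$, with $g(q,\ell x_1)=0$ on $Y$. For $q$ outside a wall, $g(q,\cdot)\ne0$.

\emph{The partition.} Partition the three variables $\ell x_j$ as in Lemma \ref{count}. The cells have mass $O(D^{-r})$, and $O(D^{2r})$ triples $\omega=(O_1,O_2,O_3)$ meet $Y$. Let $E_\omega$ be the set of $q$ outside the wall such that $\ell x_3\in O_3$ and, for some $s\in O_1$,
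\[
g(q,s)=0,\qquad-s-\ell x_3\in O_2 .
\]
This set is semialgebraic. By \eqref{miss} and \eqref{walls}, we may restrict $b_3$ to $E_\omega$ in the term $\omega$. By (P2), each $q$ belongs to $O(D^{r-1})$ of the sets $E_\omega$. So (T1) and H\"older's inequality give
\[
|T(b)|\lesssim D^{-r\tau-3ru+rv}\sum_\omega\nu_3(E_\omega)^v\lesssim D^{-r\tau-3ru+rv+2r(1-v)+(r-1)v}=D^{r\theta-v}.
\]
By \eqref{smallr} this tends to $0$ as $D\to\infty$. Hence $T=0$, a contradiction. \qed

\subsection{Proof of Proposition \ref{p3}}\label{curved}

\emph{Step 1: reduction to a curved hypersurface.} Let $t=\dim Z$, $s_j=\dim Z_j$ and $s=s_1+s_2+s_3$. Put
\[
e=2s-3t=\sum_{i<j}(s_i+s_j-t),
\]
which is a sum of nonnegative integers. By \eqref{phys} with $\ell=I$,
\[
e<3d\theta-\kappa(3d-s)<6v-\kappa(3d-s).
\]
So $e\le2$. If $e=2$, then $s\equiv1\pmod3$, whence $3d-s\ge2$ and $e<6v-2\kappa=2$. Therefore $e\le1$, and we may assume that $t=s_1+s_3=s_2+s_3$.

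By irreducibility, $Z$ projects onto all of $Z_1\times Z_3$ and onto all of $Z_2\times Z_3$. Hence $Z_1+Z_3-Z_3\subset Z_1$, and $Z_1$ is invariant under the span of $Z_3-Z_3$. Suppose that a nonzero functional $\ell$ is constant on $Z_3$. Then $\dim[\ell x]=\dim[\ell x_1]=\dim[\ell x_2]$, which contradicts \eqref{phys} because $2u\ge1$. So the span is $\R^d$, and $Z_1=Z_2=\R^d$. As $e\le1$ and $Z\ne X$, we conclude that $Z=\{x_3\in Z_3\}$, where $Z_3$ is an irreducible hypersurface and not a hyperplane.

Let $\rho$ generate the ideal of $Z_3$. Let $\ell:\R^d\to\R^r$ be the quotient by $\{w:w\cdot\nabla\rho\equiv0\}$, and regard $\rho$ as a polynomial on $\R^r$. Then $r\ge2$. For $0\ne w\in\R^r$, the polynomial $w\cdot\nabla\rho$ is nonzero and has lower degree than $\rho$. So
\begin{equation}\label{nocyl}
\dim\{\rho=0,\ w\cdot\nabla\rho=0\}\le r-2 .
\end{equation}

From now on $x,y,z\in\R^r$ stand for $\ell x_1,\ell x_2,\ell x_3$, and $\mu_j$ and $Z$ are replaced by their images. We identify a point of $Z$ with its pair $(x,y)$. Fix $|b_j|\le1$, and let $T[G_1,G_2,G_3]$ be the value of $T$ on the functions $b_j\one_{G_j}(\ell x_j)$. If the sets $G_j$ lie in translates of one box $B\subset\R^r$, then (T1) gives
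\begin{equation}\label{box}
|T[G_1,G_2,G_3]|\lesssim|B|^{\tau+\eps}\prod\mu_j(G_j)^u .
\end{equation}
In particular, removing a set of mass $m$ from one variable changes $T(b)$ by $O(m^u)$. We shall show that $T(b)=0$.

\emph{Step 2: cells and labels.} Partition $x,y,z$ as in Lemma \ref{count}. The cells have diameter $O(1/D)$ and masses $O(D^{-r})$, $O(D^{-r})$ and $O(D^{1-r})$ respectively. Only $O(D^{2r-1})$ triples $\omega=(O_1,O_2,O_3)$ meet $Z$. By \eqref{miss} and \eqref{walls}, we may restrict $z$ to $\{\rho=0,\ \nabla\rho\ne0\}$. At a total cost of at most $1/D$, we replace all cells by compact subsets. Let $Z_\omega=Z\cap(O_1\times O_2\times O_3)$.

Fix a large constant $C_1$ depending on $\rho$, and let $t_D>0$ be small. Say that a dyadic cube of side $s$ in the $x$-space is \emph{incident} to $(\omega,y)$ if it contains a point $x$ with
\[
|\rho(-x-y)|\le C_1s,\qquad\operatorname{dist}((x,y),Z_\omega)\le t_D .
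\]
Incidence of cubes in the $y$-space to pairs $(\omega,x)$ is defined symmetrically. The next lemma holds in either variable. Its proof is given in Section \ref{verify}.

\begin{lemma}\label{label}
There are $t_D>0$ and a constant $C_2$, the latter independent of $D$, with the following property. Let $\Gamma\ge1$, and let $\mathcal Q$ be a finite family of dyadic cubes of a common side $s$, small in terms of $D$. One can attach sets of labels $\omega$ to the cubes so that:
\begin{enumerate}[\rm(i)]
\item for each $(\omega,y)$, at most $\Gamma(\#\mathcal Q)^{1-1/r}$ cubes without the label $\omega$ are incident to $(\omega,y)$;
\item only $O_D(\Gamma^{-r}\#\mathcal Q)$ cubes carry more than $C_2D^{r-2}$ labels.
\end{enumerate}
\end{lemma}

\emph{Step 3: choice of a scale.} Let $\eta=\eps/7$, and fix an integer $I>(2r+2)/\eta$. For a small dyadic number $\delta_0$, put $\delta_i=\delta_0^{2^i}$ for $0\le i\le I$. Below, $o(1)$ refers to $\delta_0\to0$ with $D$ fixed. For $j=1,2$, assign to each point the numbers $\sigma_j(i)\in\eta\mathbb Z_{\ge0}$ determined by
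\[
\delta_i^{\sigma_j(i)+\eta}<\mu_j(\text{the dyadic }\delta_i\text{-cube containing the point})\le\delta_i^{\sigma_j(i)} .
\]
The points in a cube of mass zero, or with some $\sigma_j(i)>r+1$, have total mass $o(1)$, and we remove them. The others fall into classes according to the sequence $(\sigma_j(i))_i$. The number of classes is bounded independently of $D$ and $\delta_0$.

Fix a class $\mathcal C_1$ of points $x$ and a class $\mathcal C_2$ of points $y$. The sum $\sigma_1(i)+\sigma_2(i)$ cannot decrease $I$ times in a row. Choose $i<I$ such that, with $\delta=\delta_i$, $\sigma_j=\sigma_j(i)$ and $\sigma_j'=\sigma_j(i+1)$,
\begin{equation}\label{scale}
\sigma_1'+\sigma_2'\ge\sigma_1+\sigma_2 .
\end{equation}
For $j=1,2$, apply Lemma \ref{label} with $\Gamma=\delta^{-2\eta}$ to the following families.
\begin{itemize}
\item The \emph{coarse} family consists of the $\delta$-cubes meeting $\mathcal C_j$. It has at most $\delta^{-\sigma_j-\eta}$ members.
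\item Each of these cubes has a \emph{fine} family, consisting of its $\delta^2$-subcubes meeting $\mathcal C_j$. It has at most $\delta^{\sigma_j-2\sigma_j'-2\eta}$ members.
\end{itemize}
Within a family, the masses of the cubes differ by a factor of at most $\delta^{-2\eta}$. The cubes in (ii) therefore have total mass $O_D(\delta^{2r\eta-2\eta})=o(1)$, and we remove them from $\mathcal C_j$.

For each $\omega$ and $j=1,2$, write $O_j\cap\mathcal C_j=N_{j,\omega}\sqcup G_{j,\omega}$. Here $N_{j,\omega}$ consists of the points whose coarse or fine cube carries the label $\omega$. The contribution of the pair of classes is
\begin{equation}\label{three}
\sum_\omega\Big(T[N_{1,\omega},O_2\cap\mathcal C_2,O_3]+T[G_{1,\omega},N_{2,\omega},O_3]+T[G_{1,\omega},G_{2,\omega},O_3]\Big).
\end{equation}

\emph{Step 4: the narrow terms.} We have $\sum_\omega\mu_j(N_{j,\omega})\lesssim D^{r-2}$. By \eqref{box} and H\"older's inequality, the first two terms in \eqref{three} sum to at most a constant times
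\begin{equation}\label{narrow}
D^{-r\tau-(2r-1)u}\,D^{(2r-1)v+(r-2)u}=D^{r\theta-1}.
\end{equation}

\emph{Step 5: the broad term.} Fix $\omega$ and write $G_j=G_{j,\omega}$. In this step constants may depend on $D$. Cut $O_3$ by $\delta$-cubes into $O(\delta^{1-r})$ caps $\Theta$. For each cap, tile $\R^r$ by plates of size $\delta\times\dots\times\delta\times\delta^2$, whose short side is parallel to $\nabla\rho$ at a point of $\Theta$. The cap lies in a bounded dilate of such a plate.

Consider the triples $R=(H_1,H_2,\Theta)$, with $H_1,H_2$ plates for $\Theta$, such that $(G_1\cap H_1)\times(G_2\cap H_2)\times\Theta$ contains a point $(x_R,y_R,z_R)$ of $Z$. Put
\[
a_R=\mu_1(G_1\cap H_1),\qquad b_R=\mu_2(G_2\cap H_2),\qquad c_R=\mu_3(\Theta).
\]
By \eqref{miss} and \eqref{box},
\begin{equation}\label{broad}
|T[G_1,G_2,O_3]|\lesssim\delta^{(r+1)(\tau+\eps)}\sum_R(a_Rb_Rc_R)^u .
\end{equation}
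Given $\Theta$, each of the two plates determines the other up to $O(1)$ choices. Hence
\begin{equation}\label{easy}
\#\{R\}\lesssim\delta^{-2r},\qquad\sum_R(a_Rb_R)^{1/2}c_R\lesssim1 .
\end{equation}

The labels give two more estimates. If $x\in H_1$, then $|x-x_R|\lesssim\delta$, and Taylor's formula gives $|\rho(-x-y_R)|\le C_1\delta^2$. So each fine cube meeting $G_1\cap H_1$ is incident to $(\omega,y_R)$, and it lacks the label $\omega$. Since $H_1$ meets $O(1)$ coarse cubes, Lemma \ref{label}(i) yields
\[
a_R\lesssim\delta^{-2\eta}\big(\delta^{\sigma_1-2\sigma_1'-2\eta}\big)^{1-1/r}\delta^{2\sigma_1'}\le\delta^{(1-1/r)\sigma_1+2\sigma_1'/r-4\eta}.
\]
The same argument applies to $b_R$. By \eqref{scale},
\begin{equation}\label{sup}
a_Rb_R\lesssim\delta^{(1+1/r)(\sigma_1+\sigma_2)-8\eta}.
\end{equation}

Next fix a point $x$, and consider the triples with $x\in H_1$. The coarse cube containing $y_R$ is incident to $(\omega,x)$ and lacks the label $\omega$. Since $z_R=-x-y_R+O(\delta)$, this cube determines $R$ up to $O(1)$ choices. By Lemma \ref{label}(i), there are $O(\delta^{-(1-1/r)\sigma_2-3\eta})$ such triples. Integrating in $x$, and arguing symmetrically in $y$, we get
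\[
\sum_Ra_R\lesssim\delta^{-(1-1/r)\sigma_2-3\eta},\qquad\sum_Rb_R\lesssim\delta^{-(1-1/r)\sigma_1-3\eta}.
\]
When these bounds are combined with \eqref{sup}, the $\sigma_j$ cancel:
\begin{equation}\label{incidence}
\sum_R(a_Rb_R)^{\frac r{r+1}}\le\max_R(a_Rb_R)^{\frac{r-1}{2(r+1)}}\Big(\sum_Ra_R\sum_Rb_R\Big)^{1/2}\lesssim\delta^{-7\eta}.
\end{equation}

Write
\[
(abc)^u=\big((ab)^{1/2}c\big)^u\big((ab)^{\frac r{r+1}}\big)^{\frac{u(r+1)}{2r}},
\]
and apply H\"older's inequality with \eqref{easy} and \eqref{incidence}. If the two outer exponents sum to less than $1$, the remaining exponent $1-u(3r+1)/(2r)$ falls on $\#\{R\}$. Otherwise no such factor is needed. By (II),
\[
2r-(3r+1)u=(r+1)\kappa-2v\le(r+1)\tau .
\]
So in both cases $\sum_R(a_Rb_Rc_R)^u\lesssim\delta^{-(r+1)\tau-7\eta}$. By \eqref{broad}, the broad term is $O_D(\delta^{r\eps})=o(1)$.

Now sum over $\omega$ and over the pairs of classes, and let $\delta_0\to0$. By \eqref{narrow},
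\[
|T(b)|\lesssim D^{r\theta-1}+D^{-1},
\]
with a constant independent of $D$. Since $r\theta<1$, we get $T(b)=0$, a contradiction. \qed

\subsection{Verification of Lemma \ref{label}}\label{verify}
Fix $x$ and $w\ne0$. By \eqref{nocyl} and (P2), at most $C_2D^{r-2}$ of the sets $Z_\omega$ contain a point $(x,y)$ with $w\cdot\nabla\rho(-x-y)=0$. The constant $C_2$ does not depend on $x$, $w$ or $D$.

The sets $Z_\omega$ are compact and finite in number. Hence the following holds when $t_D$ is small enough. If $\operatorname{dist}((x,y_\omega),Z_\omega)\le2t_D$ for more than $C_2D^{r-2}$ indices $\omega$, then some $r$ of the vectors $\nabla\rho(-x-y_\omega)$ have determinant at least $t_D$ in absolute value. Indeed, a limit of counterexamples would have all these vectors in one hyperplane $w^\perp$.

For each $\omega$ we proceed greedily. As long as there is a $y$ for which (i) fails, select the pair $(\omega,y)$ and attach the label $\omega$ to all cubes incident to it. Each selection labels more than $\Gamma(\#\mathcal Q)^{1-1/r}$ new cubes. So (i) holds after a total of $O_D(\Gamma^{-1}(\#\mathcal Q)^{1/r})$ selections.

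Let $x$ be the center of a cube with more than $C_2D^{r-2}$ labels. If $s$ is small, there are selected points $y_1,\dots,y_r$ with
\[
|\rho(-x-y_i)|\lesssim s\quad(1\le i\le r),\qquad\big|\det\big(\nabla\rho(-x-y_i)\big)_{i=1}^r\big|\ge t_D .
\]
All these points lie in a fixed bounded set. The map $x\mapsto(\rho(-x-y_i))_i$ is bi-Lipschitz on a ball of radius $c(t_D)$ about any such center. So each $r$-tuple of selected points accounts for $O_D(1)$ cubes. There are $O_D(\Gamma^{-r}\#\mathcal Q)$ tuples, which proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{BB} S. Barone and S. Basu, \emph{Refined bounds on the number of connected components of sign conditions on a variety}, Discrete Comput. Geom. 47 (2012); arXiv:1104.0636.

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{Finite bounds for H\"older--Brascamp--Lieb multilinear inequalities}, Math. Res. Lett. 17 (2010); arXiv:math/0505691.

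\bibitem{BJ} J. Bennett and E. Jeong, \emph{Fourier duality in the Brascamp--Lieb inequality}, arXiv:2011.13762.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{C} M. Christ, \emph{Multilinear oscillatory integrals via reduction of dimension}, arXiv:1107.2352.

\bibitem{CLTT} M. Christ, X. Li, T. Tao and C. Thiele, \emph{On multilinear oscillatory integrals, nonsingular and singular}, Duke Math. J. 130 (2005).

\bibitem{CS} M. Christ and D. Oliveira e Silva, \emph{On trilinear oscillatory integrals}, Rev. Mat. Iberoam. 30 (2014), 667--684.

\bibitem{Ge} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem{GGX} M. Gilula, P. T. Gressman and L. Xiao, \emph{Higher decay inequalities for multilinear oscillatory integrals}, arXiv:1612.00050.

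\bibitem{GOX} M. Gilula, K. O'Neill and L. Xiao, \emph{Oscillatory Loomis--Whitney and projections of sublevel sets}, arXiv:1903.12300.

\bibitem{GU} P. T. Gressman and E. Urheim, \emph{Multilinear oscillatory integral operators and geometric stability}, arXiv:1912.08737.

\bibitem{GX} P. T. Gressman and L. Xiao, \emph{Maximal decay inequalities for trilinear oscillatory integrals of convolution type}, J. Funct. Anal. 271 (2016); arXiv:1511.05233.

\bibitem{Gr} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H os distinct distances problem in the plane}, Ann. of Math. 181 (2015).

\bibitem{H} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).

\bibitem{IM} I. A. Ikromov and D. M\"uller, \emph{Fourier Restriction for Hypersurfaces in Three Dimensions and Newton Polyhedra}, Princeton University Press, 2016.

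\bibitem{Li} X. Li, \emph{Bilinear Hilbert transforms along curves, I: The monomial case}, Anal. PDE 6 (2013).

\bibitem{NOZ} A. Niepla, K. O'Neill and Z. Zeng, \emph{Estimating oscillatory integrals of convolution type in $\R^d$}, arXiv:1811.05098.

\bibitem{NOZ2} A. Niepla, K. O'Neill and Z. Zeng, \emph{Decay rate of $n$-linear oscillatory integral operators in $\R^2$}, arXiv:1811.05520.

\bibitem{O} T. Orponen, \emph{On the dimension and smoothness of radial projections}, Anal. PDE 12 (2019).

\bibitem{PS} D. H. Phong and E. M. Stein, \emph{The Newton polyhedron and oscillatory integral operators}, Acta Math. 179 (1997).

\bibitem{T} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem{X} L. Xiao, \emph{Sharp estimates for trilinear oscillatory integrals and an algorithm of two-dimensional resolution of singularities}, Rev. Mat. Iberoam. 33 (2017); arXiv:1311.3725.

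\end{thebibliography}

\end{document}
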